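# The Communication Complexity of Distributed Mixed-Integer Linear Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the constraints of a mixed-integer linear program are held by different agents, the agents must communicate to solve it. This paper determines how many bits they need at high accuracy, up to a factor logarithmic in the dimension. Suppose there are $d_Z$ binary and $d_R$ continuous variables. We first give a cutting-plane algorithm that finds an $\epsilon$-suboptimal solution with $O(2^{d_Z}d_R^2\log d_R\log(1/\epsilon))$ bits. Second, as the main result, we prove that every protocol needs $\Omega(2^{d_Z}d_R^2\log(1/\epsilon))$ bits once $\log(1/\epsilon)\ge\max\{d_Z,d_R\log d_R\}$. The protocol may be randomized and may use arbitrary messages, any number of rounds and unlimited local computation. Without integer variables, this settles at high accuracy a question open since the 1987 work of Tsitsiklis and Luo: the communication complexity of convex optimization is quadratic in the dimension, not linear.

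## I. Introduction

Mixed-Integer Linear Programs (MILPs) model task assignment, trajectory planning and hybrid control problems. In a network, their constraints are usually known to different agents. We consider the problem

$$\min_z\ c^\top z\quad\text{subj. to}\quad z\in P_1\cap\dots\cap P_N,\quad z=(x,y)\in\{0,1\}^{d_Z}\times[-1,1]^{d_R},\tag{1}$$

where all agents know the cost $c$, with $\|c\|_1\le1$, and only agent $i$ knows the polyhedron $P_i$.

Testa, Rucco and Notarstefano [1] showed that agents with limited communication can reach an $\epsilon$-suboptimal solution in finitely many rounds, by exchanging $d_Z+d_R$ constraints at a time. Their analysis does not say how much communication is needed, by their algorithm or by any other. We address this question.

The related work falls into two groups, algorithms and lower bounds.

As for algorithms, constraint exchange goes back to [2], and was extended to MILPs in [1], [3]. Decomposition methods such as [4] treat a different problem class. Tsitsiklis and Luo [5] were the first to count bits. For two agents minimizing a sum of convex functions of $d$ variables, they gave a protocol with $O(d^2\log\frac1\epsilon(\log d+\log\frac1\epsilon))$ bits. More economical cutting-plane protocols appear in [6].

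As for lower bounds, [5] proves $\Omega(d\log\frac1\epsilon)$, essentially the length of the solution, and leaves the gap open. That bound is extended to many agents in [7]. In [8], solving linear systems with $L$-bit entries exactly is shown to need $\Omega(d^2L)$ bits. Exact solutions have about $dL$ bits per coordinate, so this is again $d\log\frac1\epsilon$. Other results restrict the algorithm: to prescribed local operations [9], to streaming [10], or to one-bit queries to a first-order oracle [11], [12]. For unrestricted protocols without integer variables, we know of no earlier lower bound that grows faster than $d^2+d\log\frac1\epsilon$.

This paper makes two contributions. The first is a simple algorithm that exchanges coarsely quantized cuts. The second and main one is a lower bound for all protocols, which matches the algorithm at high accuracy up to a factor $\log d_R$. Its proof has three parts.

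1. We hide a linear map in the middle digits of a product of the two agents' matrices. Applying the map to a new vector then costs $\Omega(d_R\log\frac1\epsilon)$ bits.
2. We build a convex function whose minimum value can be found only by applying the map to $\Omega(d_R)$ unpredictable vectors, one after another.
3. We place an independent copy of this problem at each binary assignment.

Several ingredients have precedents. The algorithm is the center-of-gravity method with rounded cuts, as in [5], [6]. The cost of a single high-precision inner product was studied in [6]. Perturbations at nested scales go back to [13]. Revealing the pointers of a chain one at a time comes from [14]. Lemma IV.3 is a variant of the inner-product extractor [15], our moment arguments resemble those of [16], and the direct sum step is that of [17], [18].

Section II collects the tools we use. Section III gives the setup and states the results, and Section IV proves them.

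*Notation.* Logarithms are in base 2, and $\|\cdot\|$ is the Euclidean or operator norm. The letters $\kappa,\kappa_1,\kappa_2,\dots$ and the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write $I(\cdot\,;\cdot)$ for mutual information, $\varphi^*$ for the convex conjugate of $\varphi$, and $W_{<i}$ for $(W_1,\dots,W_{i-1})$.

## II. Cutting Planes and Communication Protocols

### A. Cuts through the centroid

A convex body in $\mathbb R^d$ is *isotropic* if the uniform distribution on it has mean zero and identity covariance. Such a body has three properties.

- Every halfspace with $0$ on its boundary contains at least a fraction $1/e$ of its volume [19].
- It lies in the ball of radius $d+1$ about $0$ [20].
- Its marginal density along any unit vector is at most $1$ [21, Lemma 5.5].

### B. Protocols and leakage

Two agents with inputs $X$ and $Y$ exchange bits, and the transcript so far determines who speaks next. If they use only private coins, the transcript $\Pi$ satisfies

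$$\Pr(\Pi=\pi\mid X,Y)=\alpha_\pi(X)\,\beta_\pi(Y)\tag{2}$$

for nonnegative functions $\alpha_\pi,\beta_\pi$.

Following [22], a block of messages $M$ *leaks at most $a$ bits about $X$* if $\sum_m\max_X\Pr(M=m\mid X,Y)\le2^a$ for all $Y$. Equivalently, $\Pr(M=m\mid X,Y)\le2^a\omega(m\mid Y)$ for some probability distributions $\omega(\cdot\mid Y)$. For a later block we condition on the earlier blocks and maximize over inputs compatible with them. Leakage adds up over consecutive blocks, and a block of $a$ bits leaks at most $a$ bits.

## III. Distributed Setup and Main Results

### A. Distributed Optimization Setup

We state the results for two agents and discuss networks in Section III-D. As in [1], a point is *$\epsilon$-suboptimal* if it is feasible and its cost exceeds the optimum by at most $\epsilon$. Here $0<\epsilon\le1/2$ and $d_R\ge2$. We make the usual interior assumption.

**Assumption III.1 (Interior).** For some optimal solution $(x^\star,y^\star)$ of (1), the set of $y$ such that $(x^\star,y)$ is feasible contains an axis-parallel cube of side $\epsilon$.

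**Definition III.2.** $\mathrm{Comm}(d_Z,d_R,\epsilon)$ is the least worst-case number of bits of a protocol, with shared randomness allowed, in which a designated agent outputs an $\epsilon$-suboptimal solution with probability at least $2/3$ on every instance satisfying Assumption III.1.

### B. Quantized Cut Exchange

The agents maintain a common body $\mathcal K$. They round each cut in coordinates in which $\mathcal K$ is isotropic, so the length of a message does not depend on $\epsilon$.

> **Distributed Algorithm.** For each $x\in\{0,1\}^{d_Z}$:
>
> **Initialization.** Set $\mathcal K=[-1,1]^{d_R}$.
>
> **Evolution.** Repeat $\lceil 3d_R\log(4/\epsilon^2)\rceil$ times:
> 1. By a fixed rule, choose coordinates $\bar y$ in which $\mathcal K$ is isotropic. Each agent reports whether the centroid satisfies its constraints.
> 2. If both do, record the centroid and remove from $\mathcal K$ all points of larger cost.
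> 3. Otherwise, the first agent with a violated constraint sends its unit outer normal, with each coordinate rounded to a multiple of $1/(10(d_R+1)^2)$. Call the rounded vector $\tilde a$. Replace $\mathcal K$ by $\mathcal K\cap\{\tilde a^\top\bar y\le1/20\}$.
>
> If the cost in step 2 or the constraint in step 3 does not depend on $y$, move on to the next $x$.
>
> **Output.** The best recorded point.

**Theorem III.3 (Upper bound).** Under Assumption III.1, the algorithm returns an $\epsilon$-suboptimal solution. Hence

$$\mathrm{Comm}(d_Z,d_R,\epsilon)=O\big(2^{d_Z}d_R^2\log d_R\log(1/\epsilon)\big).$$

### C. The Lower Bound

**Theorem III.4 (Lower bound).** Let $\Lambda=\log(1/\epsilon)$. There is a constant $\kappa$ such that, if $d_R\ge\kappa$ and $\Lambda\ge\max\{d_Z,\kappa\log d_R\}$, then

$$\mathrm{Comm}(d_Z,d_R,\epsilon)=\Omega\Big(2^{d_Z}\,d_R\,\Lambda\,\min\Big\{d_R,\ \frac{\Lambda}{\log(d_R\Lambda)}\Big\}\Big).$$

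In particular, if also $\Lambda\ge d_R\log d_R$, then $\mathrm{Comm}(d_Z,d_R,\epsilon)=\Omega\big(2^{d_Z}d_R^2\log(1/\epsilon)\big)$.

**Corollary III.5 (The Tsitsiklis–Luo problem).** Let each of two agents hold a 1-Lipschitz convex function $[-1,1]^d\to[-\frac14,\frac14]$. For large $d$ and $\epsilon\le d^{-d}$, minimizing the sum to accuracy $\epsilon$ requires $\Omega(d^2\log\frac1\epsilon)$ bits, and $O(d^2\log d\log\frac1\epsilon)$ bits suffice.

### D. Discussion

First, the results carry over to networks. Give $P_1$ and $P_2$ to two agents of any network and no constraints to the others. The bits crossing any partition that separates those two agents form a two-agent protocol, so Theorem III.4 applies to every such partition. Conversely, on a static strongly connected digraph, each step of the algorithm can pass one cut up and down fixed spanning trees. Theorem III.3 then bounds the traffic on each link.

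Second, the quantity $d_R^2\log(1/\epsilon)$ is the size of one linear programming basis written to accuracy $\epsilon$, the kind of message used in [1]. At high accuracy, one such message's worth of bits per binary assignment is thus necessary and nearly sufficient.

Third, two bits simulate any yes/no question about the output of a separation oracle that returns a violated constraint of agent 1 if there is one, and otherwise one of agent 2. So Theorem III.4 also bounds the number of such questions. At high accuracy this gives the quadratic dependence conjectured in [11] for general binary oracles, which [12] proves for two special kinds of questions.

Finally, the lower bound has limits. The hard instances have exponentially many constraints. For $\log(1/\epsilon)\ll d_R\log d_R$, the two theorems do not match.

## IV. Analysis

We first prove Theorem III.3. We then construct the hard instances, bound what a protocol can learn about one of them, and prove Theorem III.4.

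### A. Proof of Theorem III.3

In step 3, the exact unit normal $a$ satisfies $a^\top\bar y\le0$ at feasible points, and $\|a-\tilde a\|\le1/(20(d_R+1))$. Since $\|\bar y\|\le d_R+1$ on $\mathcal K$, the step removes no feasible point. It removes a fraction at least $1/e-1/(20\|\tilde a\|)>1/4$ of the volume. Step 2 removes at least $1/e$.

Consider $x=x^\star$. If the cost does not depend on $y$ and a point is recorded, that point is optimal. Otherwise, shrink the cube of Assumption III.1 towards $y^\star$ by the factor $\epsilon/2$. The result is a cube of side $\epsilon^2/2$ consisting of $\epsilon$-suboptimal points. The final volume of $\mathcal K$ is smaller than the volume of this cube, so some point of the cube is removed. Only step 2 can remove it, and the point recorded in that step has smaller cost.

Each step uses $O(d_R\log d_R)$ bits. ∎

### B. A Hidden Linear Map and a Chain of Lookups

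We use even integers $K,n$, an integer $L$ and a prime $p$ with

$$K\ge16\kappa_2,\qquad L\ge K,\qquad n\ge\kappa_3K,\qquad p\ge nL.$$

Set

$$b=\frac{nL\log p}{100},\qquad J=\Big\lfloor\frac K{8\kappa_2}\Big\rfloor.$$

The constant $\kappa_2\ge2$ is fixed in Section IV-D. The constant $\kappa_3$ is then taken so large that

$$6K^2L\log p\le Jb/8\tag{3}$$

and that $n$, $p$ and $b$ exceed all absolute constants needed below.

**The hidden map.** Let $W_1,\dots,W_L$ be $n\times K$ matrices and $A_1,\dots,A_L$ be $K\times n$ matrices, all with independent uniform entries in $\{0,\dots,p-1\}$. Over the integers, put

$$S_\ell=\sum_{i+k=\ell}A_kW_i,\qquad B=(S_2,\dots,S_L),\qquad Z=S_{L+1}.$$

The entries of $S_\ell$ are at most $p^3$. So $\|S_\ell\|\le p^4$, and $B$ takes at most $p^{4K^2L}$ values. Use these matrices as digits:

$$\hat W=\sum_ip^{-8i}W_i,\qquad\hat A=\sum_ip^{-8i}A_i,\qquad\hat B=\sum_{\ell=2}^Lp^{-8\ell}S_\ell.$$

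All three have norm at most 1. The leading digits of $\hat A\hat W$ cancel against $\hat B$. With $g=p^{8(L+1)-20}$,

$$G:=g(\hat A\hat W-\hat B)=p^{-20}(Z+E),\qquad\|E\|\le2p^{-4},\qquad\|G\|\le2p^{-16}.\tag{4}$$

**The tables.** For $j=0,\dots,J$, let $r_j=p^{-31j}$ and $\rho_j=p^{-10}r_j$. Fix a grid of half-open cubes of side $r_j$ in $\mathbb R^{2K}$. The cubes meeting the unit ball are the *cells of level $j$*. For $j<J$, a table $F_j$ assigns to each such cell an independent uniform vector in $\{0,\dots,p-1\}^K$. The table $F_J$ assigns to each cell of level $J$ an independent uniform bit.

Agent 1 receives $X=W$. Agent 2 receives $Y=(A,B,F)$. Let $\mu$ be the law of $(X,Y)$.

**The chain.** Start from $t_0=\sigma_0=0$. For $j=0,\dots,J$, let $u_j=(t_j,Gt_j)$, let $Q_j$ be the cell of level $j$ containing $u_j$, and let $v_j=F_j(Q_j)$. For $j<J$, set

$$\sigma_{j+1}=\sigma_j+\rho_jv_j,\qquad t_j'=\sigma_j-[G^\top Gt_j],\qquad t_{j+1}=t_j'+\rho_jv_j,$$

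where $[\cdot]$ rounds each coordinate to the nearest multiple of $\rho_{j+1}$. By induction $\|t_j\|\le1/2$, so each $Q_j$ exists. Call the input *regular* if every $u_j$ is at distance at least $2p^{-3}r_j$ from the boundary of $Q_j$.

**Lemma IV.1 (The chain).** Let $t^\star$ solve $t^\star=\sigma_J-G^\top Gt^\star$, and let $u^\star=(t^\star,Gt^\star)$.

1. $\|u_j-u^\star\|<p^{-3}r_j$ for all $j\le J$.
2. For $j<J$, the vector $Zv_j$ is determined by $Q_{j+1}$ and $Gt_j'$.
3. The grids can be placed so that the input is regular with probability at least $1/2$.

*Proof.* 1) For $j<J$ we have $\|v_j\|\le p^2$, so $\|\sigma_J-\sigma_j\|\le2p^2\rho_j$. Let $e_j=\|t_j-t^\star\|$. Then $e_0\le2p^2\rho_0$ and

$$e_{j+1}\le2p^2\rho_{j+1}+4p^{-32}e_j+p\rho_{j+1}.$$

By induction $e_j\le4p^2\rho_j$. Hence $\|u_j-u^\star\|\le8p^{-8}r_j$.

2) By (4),

$$Zv_j+Ev_j=p^{20}\rho_j^{-1}(Gt_{j+1}-Gt_j').$$

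The cell $Q_{j+1}$ determines each coordinate of the right side to within $p^{20}r_{j+1}/\rho_j=1/p$. Also $\|Ev_j\|\le2p^{-2}$. Rounding recovers the integer vector $Zv_j$.

3) Wherever the grids are placed, $v_0,\dots,v_{J-1}$ are independent, uniform, and independent of $(W,A)$. So the law of $u_j$ does not depend on the grids. Under a uniformly random translation of grid $j$, the point $u_j$ is too close to a boundary with probability at most $8Kp^{-3}$. Fix a translation that does at least this well, and sum over $j$. ∎

We fix such grids. For $\tau\in\{0,1\}$, let $\mu_\tau$ be $\mu$ conditioned on the input being regular and $v_J=\tau$. Regularity does not involve $F_J$, so the two conditioning events have the same probability, which is at least $1/4$.

### C. Embedding the Chain in Convex Functions

**Lemma IV.2 (Embedding).** There are a number $\Delta\ge8p^{-\kappa_4L}$ and 1-Lipschitz convex functions $f_1,f_2:[-1,1]^{2n+3K}\to[-\frac18,\frac18]$, with $f_1$ depending only on $X$ and $f_2$ only on $Y$, such that

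$$\min(f_1+f_2)=\Delta\,v_J\quad\text{for every regular input.}$$

*Proof.* We proceed in three steps.

*Step 1: a convex function containing the tables.* For a cell $Q$ of level $j$, let its core $Q^\circ$ be the set of its points at distance at least $p^{-3}r_j$ from its boundary. Write $t$ for the first $K$ coordinates of $u\in\mathbb R^{2K}$, and $t_Q$ for those of the center of $Q$. Define

$$\ell_Q(u)=-\rho_j\langle F_j(Q),t-t_Q\rangle\quad(j<J),\qquad\ell_Q(u)=\rho_Jr_JF_J(Q)\quad(j=J),$$

$$h_j(u)=\max_{Q\text{ of level }j}\Big\{\ell_Q(u)-\frac1p\operatorname{dist}(u,Q^\circ)^2\Big\}.$$

The function $\|u\|^2-\operatorname{dist}(u,Q^\circ)^2$ is a maximum of affine functions. Hence $h_j+\|u\|^2/p$ is convex. Since $J+1\le p/8$, both

$$\varphi=\tfrac12\|u\|^2+\sum_{j<J}h_j\qquad\text{and}\qquad\tilde\varphi=\varphi+h_J$$

are convex.

We claim that $h_j=\ell_Q$ on $Q^\circ$. Let $u\in Q^\circ$, let $Q'\neq Q$ be another cell of level $j$, and put $s=\operatorname{dist}(u,Q'^\circ)\ge2p^{-3}r_j$. For $j<J$,

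$$\ell_{Q'}(u)-\ell_Q(u)\le\rho_jp^2(s+2pr_j)\le2\rho_jp^6s\le s^2/p.$$

For $j=J$, the difference is at most $\rho_Jr_J\le s^2/p$. This proves the claim.

*Step 2: the duality gap.* Let the input be regular. By Lemma IV.1, $u^\star$ lies in the interior of every $Q_j^\circ$. Therefore

$$\nabla\varphi(u^\star)=\nabla\tilde\varphi(u^\star)=(t^\star-\sigma_J,\,Gt^\star)=(-G^\top Gt^\star,\,Gt^\star)=:w^\star,$$

and $\tilde\varphi(u^\star)=\varphi(u^\star)+\rho_Jr_Jv_J$.

The subspaces $\{(t,Gt)\}$ and $\{(-G^\top\lambda,\lambda)\}$ are orthogonal, and they contain $u^\star$ and $w^\star$ respectively. So $u^\star$ minimizes $\tilde\varphi$ on the first. On the second, $\varphi^*\ge-\varphi(u^\star)$, with equality at $w^\star$. Hence

$$\min_{t,\lambda}\ \tilde\varphi(t,Gt)+\varphi^*(-G^\top\lambda,\lambda)=\rho_Jr_Jv_J,\tag{5}$$

and the minimum is attained at $(t,\lambda)=(t^\star,Gt^\star)$.

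*Step 3: splitting between the agents.* Use variables $t,\lambda,\xi_3\in\mathbb R^K$ and $\xi_1,\xi_2\in\mathbb R^n$. Put

$$\psi=\tilde\varphi\big(t,\ g(\hat A\xi_1-\hat Bt)\big)+\varphi^*\big(-g(\xi_3-\hat B^\top\lambda),\ \lambda\big),$$

$$\tilde f_1=H\|\xi_1-\hat Wt\|+H\|\xi_3-\hat W^\top\xi_2\|,\qquad\tilde f_2=H\|\xi_2-\hat A^\top\lambda\|+\psi.$$

These functions are convex, $\tilde f_1$ depends only on $X$, and $\tilde f_2$ depends only on $Y$. When the three norms vanish, $\psi$ is the objective of (5).

Both $|\ell_Q(u)|$ and $\operatorname{dist}(u,Q^\circ)$ are at most $\|u\|+p$. So $\varphi$ and $\tilde\varphi$ lie between $\|u\|^2/8-O(p^2)$ and $\|u\|^2+O(p^2)$, and $|\varphi^*(w)|=O(\|w\|^2+p^2)$. A convex function bounded on a ball is Lipschitz on the concentric ball of half the radius. Hence, on the ball of radius $p$, the absolute value and the Lipschitz constant of $\psi$ are at most $p^{O(L)}$. Let $H=p^{O(L)}$ be twice such a bound, valid for all inputs.

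Take any point of the unit box, keep $(t,\lambda)$, and recompute $\xi_1,\xi_2,\xi_3$ so that the three norms vanish. The point stays in the ball of radius $p$ and moves by at most twice the sum of the norms. So $\tilde f_1+\tilde f_2$ is at least the value in (5) throughout the box. The minimizer of (5), with its $\xi_1,\xi_2,\xi_3$, lies in the box and attains that value.

Dividing both functions by a suitable $p^{O(L)}$ gives $f_1,f_2$. Since $J\le L$, we get $\Delta=p^{-O(L)}$. ∎

### D. Technical Results on Protocols

**Lemma IV.3 (Inner products).** Let $(w,e,\mathcal G)$ and $(T,e',\mathcal G')$ be independent, where $w\in\mathbb F_p^n$, $T\in\mathbb F_p^{K\times n}$, $e,e'\in\mathbb F_p^K$, and $\mathcal G,\mathcal G'$ are events. Suppose that, for all $w_0$ and $T_0$,

$$\Pr(w=w_0,\mathcal G)\le p^{-0.9n},\qquad\Pr(T=T_0,\mathcal G')\le p^{-0.9Kn}.$$

Then $\Pr(Tw+e=e',\ \mathcal G,\ \mathcal G')\le2p^{-K/2}$.

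*Proof.* Let $\theta=p^{-K/2}$. Call a value of $(T,e')$ *popular* if the equation and $\mathcal G$ hold with probability at least $\theta$ over $(w,e,\mathcal G)$. The other values contribute at most $\theta$.

Draw $n/2$ independent copies of $(w,e,\mathcal G)$. For a popular value, the copies all satisfy the equation and have linearly independent $w$'s with probability at least

$$(\theta-p^{n/2-0.9n})^{n/2}\ge(\theta/2)^{n/2}.$$

For fixed copies with linearly independent $w$'s, at most $p^{K+Kn/2}$ matrices $T$ satisfy all the equations for some $e'$. Hence

$$\Pr(\text{popular},\mathcal G')\le(2/\theta)^{n/2}p^{K+Kn/2-0.9Kn}=2^{n/2}p^{K-0.15Kn}\le\theta.\qquad∎$$

For the rest of this subsection, fix a private-coin protocol on $(X,Y)$ with exactly $C\ge2$ bits, where

$$\log(2C+2)\le b/2.\tag{6}$$

Its last bit is its answer. Let $\nu_1(\cdot\mid\pi)$ be the law under $\mu_1$ of the bit following a prefix $\pi$ (arbitrary if $\pi$ has probability zero), and put

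$$\nu=(1-1/C)\,\nu_1+1/(2C).$$

For $i=1,2$, let $\iota_i$ be the running sum, over the bits sent by agent $i$, of

$$\log\frac{\Pr(\text{bit}\mid\text{agent } i\text{'s input},\ \pi)}{\nu(\text{bit}\mid\pi)}.$$

Agent $i$ can compute $\iota_i$, and each term is at most $\log(2C)$.

**The augmented run.** We interleave the protocol with extra messages that follow the chain. Stage $j=0,\dots,J-1$ begins with $t_j$ and $\sigma_j$ public, and has three blocks.

1. *Products.* The agents make $Gt_j$, $G^\top Gt_j$ and $Gt_j'$ public. For a product $Gt$, agent 1 sends $\hat Wt$ and agent 2 replies with $Gt$. For $G^\top\lambda$, agent 2 sends $\hat A^\top\lambda$ and $\hat B^\top\lambda$, and agent 1 replies with $G^\top\lambda$.
2. *Lookup.* Agent 2 announces $v_j$.
3. *Epoch $M_j$.* The original protocol continues until it ends, or $\iota_1\ge(j+1)b$, or $\iota_2\ge Jb$. After each bit, its sender signals whether its own threshold has been reached. Once the protocol ends or $\iota_2\ge Jb$, all later epochs are empty.

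On the support of $\mu$, all numbers in block 1 are multiples of $p^{-O(L)}$ and have size at most $p^{O(1)}$. So blocks 1 and 2 can be given a fixed total length of at most $\kappa_1b$ bits, with arbitrary contents off the support. We set

$$\kappa_2=2+\kappa_1,\qquad R=\kappa_2Jb\le Kb/8.$$

The augmented run is itself a private-coin protocol, so it satisfies (2). Let $\Pi_j$ be its transcript through stage $j$, with $\Pi_{-1}$ empty.

**Lemma IV.4 (Leakage).** Each epoch leaks at most $2b$ bits about $X$. Each initial sequence of blocks leaks at most $R$ bits about $X$, and at most $R$ bits about $Y$.

*Proof.* During one epoch, $\iota_1$ grows by at most $b+\log(2C)$. Replace agent 1's probability of sending each bit by $\nu$. This gives weights that do not depend on $X$, and the probability of each outcome of the epoch is at most $2^{b+\log(2C)}$ times its weight.

The weights of the bit strings of any one length sum to at most 1. An outcome is determined by its string and its last signal, so the total weight is at most $2C+2$. By (6), the epoch leaks at most $2b$ bits about $X$. Adding up all blocks gives $R$.

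For $Y$, we always have $\iota_2\le Jb+\log(2C)$. The same replacement for agent 2 bounds the leakage by

$$Jb+\log(2C)+J\log(2C+2)+J\kappa_1b\le R.\qquad∎$$

Under $\mu$, let $\delta_j$ be the expected total variation distance between the uniform law and the law of $v_j$ given $(\Pi_{j-1},W,A)$. The next lemma is the core of the proof. It says that the protocol never gets ahead of the chain.

**Lemma IV.5 (The next lookup is unknown).** $\delta_J\le2/p$.

*Proof.* Clearly $\delta_0=0$. We fix $j<J$ and show that $\delta_{j+1}\le\delta_j+2p^{-2}$. Probabilities are under $\mu$, and conditional laws given null events are taken to be uniform.

*Step 1: agent 2 knows much about $Wv$ for only a few $v$.* Let $V$ consist of $A$, $B$ and the transcript just before the lookup of stage $j$. For values $v$ of $v_j$ and $M$ of $M_j$, let $q_i$ be the conditional probability of the actual value of $W_iv\bmod p$, given $(V,\,v_j=v,\,M_j=M,\,W_{<i})$. Put

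$$\Phi_v(M)=\prod_{i=1}^L\frac{1+p^nq_i}{2}.$$

By (2), the tables are independent of $W$ given $(V,v_j)$. So Lemma IV.4 provides distributions $\omega(\cdot\mid V,v)$ with

$$\Pr(M_j=M\mid V,\,v_j=v,\,W)\le2^{2b}\,\omega(M\mid V,v).\tag{7}$$

Let $\bar\Phi_v=\sum_M\omega(M\mid V,v)\,\Phi_v(M)$, and call $v$ *heavy* if $\bar\Phi_v\ge2^b$. The set of heavy vectors is a function of $(V,W)$.

Fix $K/2$ vectors $v$ that are linearly independent modulo $p$, and fix a value of $V$. If $W$ is uniform, then given $W_{<i}$ the vectors $W_iv\bmod p$ are independent and uniform. Taking expectations one digit at a time shows that $\prod_v\bar\Phi_v$ has mean 1.

Under $\mu$, the transcript in $V$ leaks at most $R$ bits about $W$, and $B$ takes at most $p^{4K^2L}$ values. Summing over the values of both gives

$$\mathbb E\prod_v\bar\Phi_v\le2^Rp^{4K^2L}.$$

By Markov's inequality, a union bound and (3), the probability that there are $K/2$ linearly independent heavy vectors is at most

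$$p^{K^2/2}\cdot2^Rp^{4K^2L}\cdot2^{-bK/2}\le2^{-bK/4}.$$

Otherwise the heavy vectors lie in a subspace of $\mathbb F_p^K$ of dimension less than $K/2$.

The products block of stage $j$ is a function of $(\Pi_{j-1},W,A)$, and hence so is $V$. Thus $v_j$ is heavy with probability at most $\delta_j+p^{-K/2}+2^{-bK/4}$. If $v_j$ is not heavy, (7) and Markov's inequality give $\Phi_{v_j}(M_j)<2^{4b}$ except with probability $2^{-b}$.

*Step 2: some matching pair of digits is unknown on both sides.* From now on, $q_i$ refers to the actual $v_j$ and $M_j$. Let $q_i'$ be the conditional probability of the actual $A_i$ given $(\Pi_j,W,A_{<i})$, and put

$$\Psi=\prod_{i=1}^L\frac{1+p^{Kn}q_i'}2.$$

For fixed values of $\Pi_j$ and $W$, and uniform $A$, the mean of $\Psi$ is 1. Lemma IV.4 therefore gives $\mathbb E\Psi\le2^R$.

Let $\mathcal B$ be the event that $\Phi_{v_j}(M_j)\ge2^{4b}$ or $\Psi\ge2^{4bK}$. It is determined by $(\Pi_j,W,A)$, and

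$$\Pr(\mathcal B)\le\delta_j+p^{-K/2}+2^{-bK/4}+2^{-b}+2^{R-4bK}\le\delta_j+p^{-2}.\tag{8}$$

Every factor of $\Phi$ and $\Psi$ is at least $1/2$, and $2^{4b}=p^{nL/25}$. Outside $\mathcal B$, it follows that fewer than $L/2$ indices have $q_i>p^{-0.9n}$, and fewer than $L/2$ have $q_i'>p^{-0.9Kn}$. So outside $\mathcal B$ some index $i$ satisfies

$$q_i\le p^{-0.9n}\qquad\text{and}\qquad q'_{L+1-i}\le p^{-0.9Kn}.\tag{9}$$

*Step 3: agent 2 cannot predict $Zv_j$.* The inputs are correlated through $B$. We show that this correlation can be removed at any pair of matching digits.

Fix $i$ and put $i'=L+1-i$. For $\ell\le L$, write

$$S_\ell=\sum_{k<i}A_{\ell-k}W_k+\sum_{k\ge i}A_{\ell-k}W_k,$$

and call the second sum $S_\ell^+$. The first sum involves $W$ only through $W_{<i}$. The second involves $A$ only through $A_{<i'}$, because $\ell-k\le L-i$. Define

$$D=\big(\Pi_j,\ W_{<i},\ A_{<i'},\ (S_\ell^+)_{\ell\le L}\big).$$

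Then $D$ is a function of $(\Pi_j,W,A_{<i'})$. It is also a function of $(\Pi_j,A,B,W_{<i})$, since $S_\ell^+$ equals $S_\ell$ minus the first sum.

Given $D$, the requirement that $B$ match $(A,W)$ splits into a condition on $W$ and a condition on $(A,B)$. Together with (2), this shows that $W$ and $(A,B)$ are independent given $D$. Consequently $q_i$ and $q'_{i'}$ are the conditional probabilities, given $D$, of the actual values of $W_iv_j\bmod p$ and $A_{i'}$.

Now

$$Zv_j=\sum_{k<i}A_{L+1-k}W_kv_j\ +\ A_{i'}W_iv_j\ +\ \sum_{k>i}A_{L+1-k}W_kv_j.$$

Given $D$, the first sum is a function of $A$ and the last is a function of $W$. Let $\hat z$ be any function of $(\Pi_j,A,B)$. Apply Lemma IV.3 conditionally on $D$, with $w=W_iv_j$, $T=A_{i'}$, and the two events in (9). It shows that (9) and $Zv_j=\hat z$ hold together with probability at most $2p^{-K/2}$. Summing over $i$,

$$\Pr(Zv_j=\hat z,\ \mathcal B^c)\le2Lp^{-K/2}.\tag{10}$$

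*Step 4: the next table entry is still unknown.* Put

$$m=\max_Q\Pr(Q_{j+1}=Q,\ \mathcal B^c\mid\Pi_j,A,B).$$

The transcript $\Pi_j$ contains $Gt_j'$. So Lemma IV.1 and (10) give $\mathbb E\,m\le2Lp^{-K/2}$.

By (2), the law of $F$ given $(\Pi_j,W,A)$ depends only on $(\Pi_j,A,B)$. Under that law, let $\zeta_Q$ be the total variation distance of $F_{j+1}(Q)$ from uniform. The table entries are independent a priori, so Pinsker's inequality and Lemma IV.4 give

$$\mathbb E\sum_Q\zeta_Q^2\le I(F;\Pi_j\mid W,A)\le R.$$

The cell $Q_{j+1}$ is determined by $(\Pi_j,W,A)$, so $\delta_{j+1}=\mathbb E\,\zeta_{Q_{j+1}}$. By the Cauchy–Schwarz inequality,

$$\delta_{j+1}\le\Pr(\mathcal B)+\mathbb E\sqrt{m\sum\nolimits_Q\zeta_Q^2}\le\Pr(\mathcal B)+\sqrt{2Lp^{-K/2}R}.$$

Since $L\le p$, $R\le p^3$ and $K\ge20$, the last term is at most $p^{-2}$. With (8), this gives $\delta_{j+1}\le\delta_j+2p^{-2}$. The lemma follows because $J\le p$. ∎

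**Lemma IV.6 (Information needed for one instance).** Let $\Pi$ be the transcript of the original protocol. Then

$$\Pr_{\mu_1}(\text{answer}=1)-\Pr_{\mu_0}(\text{answer}=1)\le\frac{16}p+\frac{I_{\mu_1}(X,Y;\Pi)+4}{Jb}.$$

*Proof.* Let $\mathcal E$ be the event that the protocol ends during the augmented run with answer 1. Both $\mathcal E$ and regularity are determined by $(\Pi_{J-1},W,A)$. Hence the $\mu$-probabilities of the two events $\mathcal E\cap\{\text{regular}\}\cap\{v_J=\tau\}$, for $\tau=0,1$, differ by at most $2\delta_J$. It follows that

$$\Pr_{\mu_1}(\mathcal E)-\Pr_{\mu_0}(\mathcal E)\le8\delta_J\le16/p.$$

The protocol ends during the augmented run unless $\iota_1$ or $\iota_2$ reaches $Jb$. We bound the probability of this under $\mu_1$.

Each $\iota_i$ is a submartingale, since its expected increments are relative entropies, and $2^{-\iota_i}$ is a supermartingale. Stop $\iota_i$ when it reaches $Jb$, and use $-s\le2^{-s}$. This gives

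$$\Pr_{\mu_1}(\iota_i\text{ reaches }Jb)\le\frac{\mathbb E\,\iota_i^{\rm final}+1}{Jb}.$$

Since $\log(\nu_1/\nu)\le2/C$, we have $\mathbb E(\iota_1^{\rm final}+\iota_2^{\rm final})\le I_{\mu_1}(X,Y;\Pi)+2$. Adding these bounds proves the lemma. ∎

### E. Proof of Theorem III.4

*Parameters.* Choose a prime $p$ with $d_R\Lambda<p\le2d_R\Lambda+2$, and let $L=\lfloor\Lambda/(\kappa_4\log p)\rfloor$. Let $n$ be the largest even integer at most $d_R/3$, and $K$ the largest even integer at most $\min\{L,n/\kappa_3\}$.

If $\kappa$ is large enough, the requirements of Section IV-B hold. Moreover $2n+3K+2\le d_R$, $\epsilon\le\Delta/8$, $d_Z\le b/4$, and

$$Jb=\Omega\Big(d_R\,\Lambda\,\min\Big\{d_R,\frac\Lambda{\log(d_R\Lambda)}\Big\}\Big).$$

It remains to show that $\Omega(2^{d_Z}Jb)$ bits are necessary.

*Instances.* For each $k\in\{0,1\}^{d_Z}$, take a regular input $(X_k,Y_k)$ and its functions $f_1^k,f_2^k$ from Lemma IV.2. Agent $i$ approximates $f_i^k$ uniformly to within $\Delta/8$ by a maximum of finitely many affine functions.

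The continuous variables are $y'\in[-1,1]^{2n+3K}$, two variables $\eta_1,\eta_2\in[-1,1]$, and unused padding. The cost is $(\eta_1+\eta_2)/2$. For every $k$ and every affine piece $\ell$ of its approximation to $f_i^k$, agent $i$ holds the constraint

$$\ell(y')-\sum_{s:k_s=0}x_s-\sum_{s:k_s=1}(1-x_s)\le\eta_i.$$

For binary $x$, the constraints with $k\ne x$ are implied by those with $k=x$. All points with $\eta_1,\eta_2\ge1/2$ are feasible, so Assumption III.1 holds.

If every input has $v_J=1$, the optimal cost is at least $3\Delta/8$. If some input has $v_J=0$, it is at most $\Delta/8$. So the cost of an $\epsilon$-suboptimal point distinguishes the two cases.

A protocol for (1), with one extra bit, therefore answers 1 in the first case and 0 in the second, each with probability at least $2/3$. Pad it to a fixed length $C$. If (6) fails, then $C\ge2^{b/2-2}\ge2^{d_Z}Jb$ and we are done. So assume (6).

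*Direct sum.* Order the indices $k$, and draw all inputs independently from $\mu_1$. Let $U_k$ consist of the shared coins, $X_{<k}$ and $Y_{>k}$.

Given $U_k$, agent 1 can privately sample $X_{>k}$, and agent 2 can privately sample $Y_{<k}$. This gives a private-coin protocol for the single input $(X_k,Y_k)$. Averaged over $U_k$, it answers 1 with probability at least $2/3$ under $\mu_1$, and at most $1/3$ under $\mu_0$. Averaging Lemma IV.6 over $U_k$ gives

$$\frac13\le\frac{16}p+\frac{I(X_k,Y_k;\Pi\mid U_k)+4}{Jb}.\tag{11}$$

Next,

$$I(X_k,Y_k;\Pi\mid U_k)\le I(X_k;\Pi\mid Y_k,U_k)+I(Y_k;\Pi\mid X_k,U_k)+I(X_k;Y_k).$$

The input $X_k$ is independent of $Y_{<k}$ given $(Y_k,U_k)$. So conditioning also on $Y_{<k}$ can only increase the first term. By the chain rule, the first terms then sum over $k$ to at most $C$. By symmetry, so do the second terms.

For the third term, $\mu_1$ is pointwise at most $4p^{4K^2L}$ times the product measure under which $W,A,B,F$ are independent and uniform. Hence $I(X_k;Y_k)\le4K^2L\log p+2$.

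For some $k$, (11) and (3) thus give

$$\frac13\le\frac{16}p+\frac18+\frac{2C}{2^{d_Z}Jb}.$$

For large $p$, this yields $C\ge2^{d_Z}Jb/16$.

Finally, if $\Lambda\ge d_R\log d_R$, then $\Lambda/\log(d_R\Lambda)=\Omega(d_R)$. This gives the last statement of the theorem. ∎

### F. Proof of Corollary III.5

For the upper bound, let agent $i$ hold the set $\{f_i\le\eta_i\}$, with $\eta_i\in[-1,1]$, and minimize $(\eta_1+\eta_2)/2$. The proof of Theorem III.3 uses only separating hyperplanes, so it applies to these convex sets.

For the lower bound, Section IV-E with $d_Z=0$ shows that $\Omega(d^2\log\frac1\epsilon)$ bits are needed to decide whether the functions of Lemma IV.2 have $\min(f_1+f_2)=0$ or $\Delta$. Given an $\epsilon$-minimizer, the agents decide this by sharing a rounding of it and the two rounded function values. This takes only $O(d\log\frac1\epsilon)$ further bits. ∎

## V. Conclusion

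We showed that, at high accuracy, solving a mixed-binary linear program with distributed constraints takes $2^{d_Z}d_R^2\log(1/\epsilon)$ bits, up to a factor $O(\log d_R)$. Exchanging quantized cuts attains this bound, and no other kind of message does substantially better. The same argument gives the quadratic lower bound for the Tsitsiklis–Luo problem when $\epsilon\le d^{-d}$.

Three questions remain. The first is whether the factor $\log d_R$ can be removed. The second is whether the quadratic bound already holds when $\epsilon$ is inverse polynomial in the dimension. The third is whether it holds with only polynomially many constraints per binary assignment.
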